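\documentclass{article}
\usepackage{enumerate}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bz}{\mathbf{z}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\begin{document}

\title{Mean-field limit for a 2d spray with gyroscopic effects and singular interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper we study the mean-field limit of $N$ massive point vortices immersed in a planar perfect fluid. Moussa and Sueur derived their Vlasov-Euler spray model from this system after replacing the Biot-Savart kernel by a fixed Lipschitz kernel, and M\'enard treated the true kernel for monokinetic sprays. We consider kinetic sprays, with independent initial data.

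First we keep the true kernel in every interaction involving the fluid, and truncate only the force between two particles, at a distance as small as $\exp(-N^a)$, where $0<a<1/48$. We prove that, with high probability, every particle stays within $CN^{-1/2+2a}$ of its mean-field characteristic, and that a Dobrushin estimate holds uniformly in the truncation.

Then, for an irrotational fluid, we remove the truncation and prove propagation of chaos in total variation at the rate $N^{-1/2+\eps}$. This part also applies to the repulsive 2d Vlasov-Poisson system. Removing the truncation in the presence of fluid vorticity is left open.
\end{abstract}

\section{Introduction}

\subsection{The systems under study}

Moussa and Sueur \cite{MS} proposed to describe a spray in a two-dimensional perfect fluid by the equations
\begin{eqnarray}
\label{VE1} \partial_t \omega + \div_x (\omega u) &=& 0,\\
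\label{VE2} \partial_t f + \div_x (f\xi) + \div_\xi \big(f(\xi-u)^\perp\big) &=& 0,
\end{eqnarray}
where
\begin{equation}
\label{VE3}
u := K[\omega+\rho],\qquad \rho := \int_{\R^2} f\,d\xi,\qquad K[g] := H\star g,\qquad H(x) := \frac{x^\perp}{2\pi|x|^2},
\end{equation}
and $x^\perp=(-x_2,x_1)$. The unknowns are the fluid vorticity $\omega(t,x)$ and the density $f(t,x,\xi)$ of particles with position $x\in\R^2$ and velocity $\xi\in\R^2$.

Our aim is to obtain \eqref{VE1}--\eqref{VE3} from the dynamics of $N$ particles, each of mass and circulation $1/N$. Given a core radius $\eta\geq0$, set
\[
H_\eta(x) := \frac{x^\perp}{2\pi \max(|x|,\eta)^2}.
\]
The vorticity $\omega^N$ and the particles $Z_i=(X_i,V_i)$ evolve by
\begin{gather}
\label{N1} \partial_t\omega^N+\div_x(\omega^N u^N)=0,\qquad u^N := K[\omega^N]+\frac1N\sum_{j=1}^N H(\cdot-X_j),\\
\label{N2} X_i'=V_i,\qquad V_i'=\Big(V_i-K[\omega^N](X_i)-\frac1N\sum_{j\neq i}H_\eta(X_i-X_j)\Big)^\perp,\\
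\label{N3} \omega^N(0)=\omega_0,\qquad Z_i(0)=z_i .
\end{gather}
For $\eta=0$ this is the massive vortex-wave system, which arises when rigid bodies shrink to points \cite{GLS,GS}. A positive $\eta$ changes only the force between two particles closer than $\eta$.

\subsection{A comparison with some earlier mean-field limits}

In \cite[Theorem 1 and Corollary 1]{MS} the kernel $H$ is replaced everywhere, including in the limit system, by a bounded Lipschitz kernel. Dobrushin's method \cite{Dobrushin} then gives a stability estimate in the Wasserstein distance $W_1$, for measure data. For the kernel $H_\eta$ its constant is $\exp(Ct/\eta^2)$, which is of use only if $\eta$ is at least of order $(\ln N)^{-1/2}$. M\'enard \cite{Menard} reached $\eta=0$ with the modulated energy of Duerinckx and Serfaty \cite{Serfaty}, but only for monokinetic limits $f=\rho\,\delta_{\xi=v(t,x)}$. We know of no previous result for a singular kernel when the spray has a spread of velocities and is coupled to a fluid vorticity.

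Without the vorticity and the term $\xi^\perp$, one is left with the repulsive Vlasov-Poisson system, for which more is known. Hauray and Jabin \cite{HJ} treated forces less singular than $|x|^{-1}$. The comparison of trajectories developed by Lazarovici and Pickl \cite{LP} and by Grass \cite{Grass} was brought by Feistl-Held and Pickl \cite{FP} to a cutoff of order $N^{-2}$ in dimension two. Recently Duerinckx and Jabin \cite{DJ}, extending the duality method of \cite{BDJ}, derived the 2d Vlasov-Poisson system without cutoff. They also cover attractive and slightly more singular forces, and they identify the fluctuations. Their convergence of the marginals is narrow and without a rate, and individual trajectories are not controlled. According to \cite[Section 1.3]{DJ}, a quantitative version would give at best a small power of $N$. Nam and Nguyen \cite{NN} prove a qualitative result in the presence of a vanishing noise. The duality method starts from the Liouville equation on $\R^{4N}$, which is not available for \eqref{N1}--\eqref{N2} when $\omega_0\neq0$.

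We borrow several ideas from these works. The comparison with independent characteristics, with a weight $\sqrt{\ln N}$ between positions and velocities, is from \cite{LP}. The integration of the force along an encounter is from \cite{HJ,Grass}, and the separate treatment of a few bad particles is from \cite{Grass,FP}. As in \cite{Menard}, we compare the vorticities in a Lebesgue norm. Section \ref{Exact} is a pathwise version of the relative entropy method of Jabin and Wang \cite{JW}. What we add is a cancellation which makes the net impulse of an encounter insensitive to $\eta$, an energy estimate for slow pairs, and a bootstrap on the density of the $N$-particle law which excludes exponentially close encounters.

\subsection{Plan of the paper}

Section \ref{Tools} contains our assumptions on the limit solution and some preliminary estimates.

In Section \ref{Derivation} we derive \eqref{VE1}--\eqref{VE3}, with its singular kernel, from \eqref{N1}--\eqref{N3} for every $\eta$ between $\exp(-N^a)$ and $N^{-1/2}$ (Theorem \ref{Main} and Corollary \ref{Dob}). For $\eta=0$ the same estimates hold until two particles come within $\exp(-N^a)$ of each other.

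In Section \ref{Exact} we prove that, if $\omega_0=0$, such an encounter is unlikely (Theorem \ref{NoCut}), and we deduce a rate of propagation of chaos in total variation (Corollary \ref{TV}). We have not been able to exclude these encounters when $\omega_0\neq0$.

\subsection{A few notations}

We write $z=(x,\xi)\in\R^4$, $\bz=(z_1,\dots,z_N)$, $\bZ=(Z_1,\dots,Z_N)$, $X_{ij}=X_i-X_j$ and $d_{ij}=|z_i-z_j|$. The law of $\bz$ is $\PP=f_0^{\otimes N}$. A subset of $(\R^4)^N$ is called symmetric if it is invariant under permutations of the particles. We fix $a\in(0,1/48)$ and set
\begin{equation}
\label{scales}
L:=N^a,\quad \Lambda:=\sqrt{\ln N},\quad \delta:=N^{-1/2}\ln N,\quad \ell:=N^{-1/2}L^2,\quad \ell_*:=N^{-1/2}L^{10}.
\end{equation}
The constants $C,c>0$ depend only on $a$, on $T$ and on the limit solution, and $N$ is always large enough in terms of these. The symbol $N^{o(1)}$ stands for a quantity bounded by $C_\eps N^\eps$ for every $\eps>0$, with the same uniformity. We will often use that, for $s>0$,
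\begin{equation}
\label{LipH}
|H_s(y)|\leq\frac1{\max(|y|,s)},\qquad |H_s(x)-H_s(y)|\leq\frac{Cs}{\max(|y|,s)^2}\quad\text{if }|x-y|\leq s .
\end{equation}

\section{A few tools}
\label{Tools}

\subsection{The limit flow}

Throughout the paper $T>0$ is fixed, $\omega_0$ is Lipschitz and compactly supported, with no sign condition, and $f_0$ is a bounded and compactly supported probability density. We assume that $(\omega,f)$ solves \eqref{VE1}--\eqref{VE3} with these data and that
\begin{equation}
\label{Hyp}
u\in L^\infty\big(0,T;W^{1,\infty}(\R^2)\big).
\end{equation}
If $f_0$ is Lipschitz, such a solution exists for every $T$, by \cite[Theorem 3]{MS} and the bound on $\nabla u$ in its proof.

Let $\Sigma_t$ be the flow of the vector field $(\xi,(\xi-u)^\perp)$. It preserves the Lebesgue measure, and $f(t)=f_0\circ\Sigma_t^{-1}$. On $[0,T]$ the functions $f$, $\rho$, $\omega$ and $\nabla\omega$ are bounded and supported in fixed compact sets. Moreover there is $C_0\geq1$ such that $y(t):=\Sigma_tz-\Sigma_tz'$ and $d:=|z-z'|$ satisfy
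\begin{equation}
\label{bilip}
d/C_0\leq|y(t)|\leq C_0d,\qquad |y'(t)|\leq C_0d .
\end{equation}
We fix a ball $\mathcal B\subset\R^4$ containing the $1$-neighbourhood of the support of $f_0$. The mean-field characteristics are $\bar Z_i=(\bar X_i,\bar V_i):=\Sigma_tz_i$.

\subsection{Binary encounters}

The absolute impulse of an encounter carries a factor $\ln(1/\eta)$. The second part of the next lemma shows that this factor nearly disappears from the net impulse.

\begin{Lemma}
\label{Enc}
There is $c_0>0$ with the following property. Let $z\neq z'$ be in $\mathcal B$, with $y$ and $d$ as above. Let $J\subset[0,T]$ be a compact interval with $|J|\leq c_0$, and let $x\in C^1(J;\R^2)$ satisfy $|(x,x')-y|\leq\theta d$ on $J$, where $0\leq\theta\leq c_0$.
\begin{enumerate}[(a)]
\item For $0<s\leq1/2$,
\[
\int_J\frac{dt}{\max(|x|,s)}\leq\frac{C\ln(1/s)}{d},\qquad \int_J\frac{s\,dt}{\max(|x|,s)^2}\leq\frac Cd .
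\]
\item If $0<\eta\leq r\leq\min(\theta d,1/2)$ and $|x|>r$ at both ends of $J$, then
\[
\Big|\int_J(H_\eta-H_r)(x(t))\,dt\Big|\leq\frac Cd\big(1+\theta\ln(1/\eta)\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Take $c_0:=1/(4C_0(1+C_0))$. If $|x|>d/(4C_0)$ on $J$, then (a) is clear and the integrand in (b) vanishes. Otherwise let $t_0$ minimize $|x|$, and let $e$ be the velocity component of $y(t_0)$. By \eqref{bilip},
\begin{equation}
\label{straight}
|e|\geq\frac d{2C_0},\qquad |x'(t)-e|\leq(\theta+C_0|t-t_0|)\,d\leq\frac{|e|}2\quad\text{on }J.
\end{equation}
Thus $x\cdot e/|e|$ is bounded and increases at a speed at least $d/(4C_0)$. Taking it as the integration variable gives (a).

For (b) we may assume that $\{|x|\leq r\}$ is not empty. Let $[t_1,t_2]$ be the smallest interval containing this set. It contains $t_0$, we have $|x(t_1)|=|x(t_2)|=r$, and $t_2-t_1\leq Cr/d\leq C\theta$. Hence $|x'-e|\leq C\theta|e|$ on $[t_1,t_2]$, by \eqref{straight}. Identify $\R^2$ with $\mathbb C$. The complex conjugate of $(H_\eta-H_r)(x)$ is $m(|x|)/(2\pi i x)$, where
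\[
m(s):=\min(s/\eta,1)^2-\min(s/r,1)^2\in[0,1].
\]
Since $m(s)/s\leq1/\max(s,\eta)$, part (a) gives
\[
\Big|\int_{t_1}^{t_2}\frac{m(|x|)}x\,dt-\frac1e\int_{t_1}^{t_2}m(|x|)\frac{x'}x\,dt\Big|\leq\frac{C\theta\ln(1/\eta)}d .
\]
It remains to bound $\int_{t_1}^{t_2} m(|x|)x'/x\,dt$ by a constant. The real part of the integrand is the derivative of $\int_0^{|x|}m(s)\,ds/s$, so its integral is zero. For the imaginary part, note that $\operatorname{Re}(x/e)$ vanishes at most once. On each side of that time, $\operatorname{Im}(x'/x)$ is the derivative of $\arctan\big(\operatorname{Im}(x/e)/\operatorname{Re}(x/e)\big)$, which is a bounded function. An integration by parts therefore bounds the imaginary part by
\[
C+Cd\int_J|m'(|x|)|\,dt\leq C+Cd\int_J\big(\eta^{-1}\mathbf 1_{|x|\leq\eta}+r^{-1}\mathbf 1_{|x|\leq r}\big)dt\leq C,
\]
where the last step uses the second estimate of (a).
\end{proof}

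\subsection{Transport in the presence of point vortices}

\begin{Definition}
A weak solution of \eqref{N1}--\eqref{N3} on $[0,T']$ consists of a function $\omega^N\in L^\infty(0,T';L^1\cap L^\infty)$, continuous in time for the weak-$\star$ topology of $L^\infty$, and of $C^1$ curves $Z_i$, such that \eqref{N1} holds in the sense of distributions and \eqref{N2}--\eqref{N3} hold pointwise. If $\eta=0$, the positions are required to be distinct.
\end{Definition}

For $\eta=0$ and distinct initial positions, global weak solutions were constructed by Lacave and Miot \cite{LM2}. They prove uniqueness when $\omega_0$ is constant near each particle. For $\eta>0$ one obtains a solution by replacing $H$ with $H_\eps$ and letting $\eps\to0$: the vorticity stays bounded in $L^1\cap L^\infty$ and the $X_i$ in $W^{2,\infty}(0,T)$, so that along a subsequence the field of the vorticity converges locally uniformly and that of the particles in $L^1_{\rm loc}$. Our estimates hold for every weak solution, so uniqueness is not needed.

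\begin{Lemma}
\label{Fluid}
Consider a weak solution on $[0,T']$, $T'\leq T$, with $|X_i|\leq R$ for all $i$. The Lebesgue norms of the positive and negative parts of $\omega^N$ are conserved, and $\omega^N(t)$ and $\omega(t)$ are supported in a disc $B$ which depends only on $R$, $T$ and the limit solution. For $1<p<2$ the $L^p$ norm of $w:=\omega^N-\omega$ is continuous in time, and for $s\leq t$,
\begin{equation}
\label{Lp}
\|w(t)\|_{L^p}\leq\|w(s)\|_{L^p}+\|\nabla\omega\|_{L^\infty}\int_s^t\|u^N-u\|_{L^p(B)} .
\end{equation}
\end{Lemma}

\begin{proof}
We follow the renormalization argument of \cite{LM1}. The pairs $(\zeta,\sigma)=(\omega^N,0)$ and $(\zeta,\sigma)=(w,(u-u^N)\cdot\nabla\omega)$ both solve $\partial_t\zeta+\div(\zeta u^N)=\sigma$. Outside a given time interval $[s,t]$, extend $\zeta$ and the $X_j$ by their end values, and $u^N$ and $\sigma$ by $0$. The equation then holds on $\R\times\R^2$. Away from the curves $x=X_j(t)$, the field $u^N$ is divergence free and locally in $L^\infty_t(W^{1,2}_x)$. The commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL} shows that there, for $\beta\in C^1(\R)$,
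\begin{equation}
\label{renorm}
\partial_t\beta(\zeta)+\div\big(\beta(\zeta)u^N\big)=\beta'(\zeta)\sigma .
\end{equation}
To cross the curves, multiply a test function by $\prod_j\chi(|x-X_j(t)|/\eps)$, where $\chi$ is smooth, $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. For fixed $N$, the error is controlled by the time integral of
\[
\frac1\eps\sum_{j,k}\int_{|x-X_j|\leq2\eps}\Big(1+\Big|H(x-X_k)\cdot\frac{x-X_j}{|x-X_j|}\Big|\Big)dx .
\]
This quantity is bounded uniformly in $\eps$ and in time. It tends to $0$ at each time, because the scalar product vanishes when $X_k=X_j$. So \eqref{renorm} holds everywhere.

The choice $\zeta=\omega^N$ gives the conservation of the norms. Consequently $|u^N|\leq C$ for $|x|\geq R+1$. Testing the equation for $(\omega^N)^2$ against a nonnegative nondecreasing function of $|x|-Ct$, vanishing on a large disc, bounds the support. The choice $\zeta=w$, $\beta=|\cdot|^p$ gives the continuity and, by H\"older's inequality, \eqref{Lp}.
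\end{proof}

\subsection{Degenerate $U$-statistics}

Let $g$ be a probability measure and $\psi(z,z')$ a bounded symmetric function. We write $U[\psi](\bz):=\sum_{i\neq j}\psi(z_i,z_j)$. We denote by $\|\psi\|_2$ and $\|\psi\|_\infty$ the norms in $L^2(g\otimes g)$ and $L^\infty(g\otimes g)$, by $\|\psi\|_{\rm op}$ the norm on $L^2(g)$ of the operator with kernel $\psi$, and by $\|\psi\|_{\infty,2}$ the $g$-essential supremum of $\|\psi(z,\cdot)\|_{L^2(g)}$. The following inequality is due to Gin\'e, Lata\l a and Zinn \cite[Section 3]{GLZ}; see also \cite{HR}.

\begin{Proposition}
\label{Ustat}
There is a universal constant $C$ such that, if $\int\psi(z,z')\,g(dz')=0$ for $g$-almost every $z$, then for every $\lambda\geq1$,
\[
|U[\psi]|\leq C\Big(N\|\psi\|_2\lambda^{1/2}+N\|\psi\|_{\rm op}\lambda+N^{1/2}\|\psi\|_{\infty,2}\lambda^{3/2}+\|\psi\|_\infty\lambda^2\Big)
\]
outside a set of $g^{\otimes N}$-measure at most $Ce^{-\lambda}$.
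\end{Proposition}

\section{Derivation of the spray model}
\label{Derivation}

\subsection{An estimate uniform in the core radius}

Our main result reads as follows.

\begin{Theorem}
\label{Main}
Let $(\omega,f)$ be as in Section \ref{Tools} and let $0<a<1/48$. For $N$ large there is a symmetric Borel set $\mathcal G_N\subset(\R^4)^N$, with
\[
\PP(\mathcal G_N)\geq1-CN^{-1+48a},
\]
such that the following holds for every $\bz\in\mathcal G_N$ and every $T'\leq T$.
\begin{enumerate}[(a)]
\item If $\exp(-N^a)\leq\eta\leq N^{-1/2}$, every weak solution of \eqref{N1}--\eqref{N3} on $[0,T']$ satisfies, at all times,
\begin{gather}
\label{sup}\max_i|Z_i-\bar Z_i|\leq CN^{-1/2+2a},\\
\label{mean}\frac1N\sum_i|Z_i-\bar Z_i|+\|\omega^N-\omega\|_{L^1}+\|K[\omega^N-\omega]\|_{L^\infty}\leq N^{-1/2}e^{C\sqrt{\ln N}}.
\end{gather}
\item If $\eta=0$, these estimates hold for every weak solution such that $|X_i-X_j|\geq\exp(-N^a)$ on $[0,T']$ for all $i\neq j$.
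\end{enumerate}
\end{Theorem}

The set $\mathcal G_N$ is defined in terms of the limit flow alone, by the next lemma.

\begin{Lemma}
\label{Sample}
There is a symmetric Borel set $\mathcal G_N\subset(\operatorname{supp}f_0)^N$, of probability at least $1-CN^{-1+48a}$, on which:
\begin{enumerate}[(i)]
\item $\#\{j:|\bar X_j(t)-x|\leq s\}\leq CNs^2$ for all $t\leq T$, $x\in\R^2$ and $s\geq\delta$;
\item $\big|\frac1N\sum_jH_\delta(x-\bar X_j(t))-K[\rho](t,x)\big|\leq C\delta$ for all $t\leq T$ and $x\in\R^2$;
\item if $i,j,k$ are distinct and $d_{ij}\leq\ell$, then $d_{ik}>\ell_*$;
\item at most $L^8\ln N$ pairs $\{i,j\}$ satisfy $d_{ij}\leq\ell$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The $\bar X_j(t)$ are independent, with bounded density $\rho(t)$. Fix $(t,x)$. The number of them in the disc of centre $x$ and radius $2\delta$ is binomial, with mean at most $C\ln^2N$. The variables $H_\delta(x-\bar X_j(t))$ are bounded by $1/\delta$ and have second moment at most $C\ln N$, and their mean is within $C\delta$ of $K[\rho](t,x)$. Since $N\delta^2=\ln^2N$, Bernstein's inequality gives (i) for $s=2\delta$, and (ii), at the point $(t,x)$, with probability at least $1-N^{-10}$, provided the constants are large enough.

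We impose these bounds on a net of mesh $N^{-2}$ in $[0,T]\times\{|x|\leq N\}$, which has $O(N^8)$ points. The $\bar X_j$ have bounded speed and $H_\delta$ is $CN$-Lipschitz. So (i) for $s=\delta$, and (ii), follow for all $t$ and $|x|\leq N$. They are clear for $|x|>N$. A covering gives (i) for $s>\delta$.

The probability that (iii) fails is at most $CN^3\ell^4\ell_*^4=CN^{-1}L^{48}$. When (iii) holds, the pairs in (iv) are disjoint. The probability that there are $n$ disjoint such pairs is at most $(CN^2\ell^4)^n/n!=(CL^8)^n/n!$, which is less than $e^{-n}$ for $n=\lceil L^8\ln N\rceil$.
\end{proof}

For $\bz\in\mathcal G_N$ we say that $i$ is \emph{paired} if $d_{ij}\leq\ell$ for some $j\neq i$. By (iii) this partner $j$ is unique, and we denote it by $i^*$. Otherwise $i$ is \emph{single} and we set $i^*:=i$. Since $H_\eta(0)=0$ for $\eta>0$, equation \eqref{N2} reads
\begin{equation}
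\label{Fi}
V_i'=\big(V_i-u(t,X_i)-F_i\big)^\perp,\qquad F_i:=R_i+\frac1NH_\eta(X_i-X_{i^*}),
\end{equation}
where, with $w=\omega^N-\omega$,
\[
R_i:=K[w](X_i)+\frac1N\sum_{j\notin\{i,i^*\}}H_\eta(X_{ij})-K[\rho](X_i).
\]

\begin{proof}[Proof of Theorem \ref{Main}]
A solution as in (b) also solves the system with $\eta=e^{-L}$, so it suffices to prove (a).

Let $M$ be a large constant, to be fixed in Step 4. The constants $C$ in Steps 1 to 5 do not depend on it. Set
\[
p:=2-\frac1{\ln N},\qquad\tau:=\frac1{M\Lambda},\qquad t_n:=n\tau,\qquad r_n:=2^n\delta .
\]
There are at most $M\Lambda T+1$ time steps, so every $r_n$ that we use is $N^{-1/2+o(1)}$. We prove by induction on $n$ that on $[t_n,t_{n+1}]\cap[0,T']$, with $r=r_{n+1}$,
\begin{gather}
\label{B1}
|X_i-\bar X_i|\leq r\ \text{ and }\ |V_i-\bar V_i|\leq\Lambda r\ \text{ for $i$ single},\qquad\|w\|_{L^p}\leq\Lambda r,\\
\label{B2}
|Z_i-\bar Z_i|\leq\Lambda\ell\ \text{ for $i$ paired}.
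\end{gather}
Assume this for the preceding intervals. At time $t_n$, \eqref{B2} holds, and \eqref{B1} holds with $r/2$ in place of $r$. Let $I=[t_n,t_*]$ be the largest subinterval of $[t_n,t_{n+1}]\cap[0,T']$ on which \eqref{B1}--\eqref{B2} hold. By continuity, it is enough to show that they are strict at $t_*$. Up to time $t_*$ the particles stay in a fixed disc, so Lemma \ref{Fluid} applies.

\medskip\noindent
\emph{Step 1: the far field.} Set $Y_j:=X_j$ if $j$ is single and $Y_j:=\bar X_j$ if $j$ is paired. Then $|Y_j-\bar X_j|\leq r$ on $I$, and Lemma \ref{Sample}(i) gives
\begin{equation}
\label{count}
\#\{j:|Y_j-x|\leq2r\}\leq CNr^2\qquad\text{for all }x .
\end{equation}
By \eqref{LipH},
\[
|H_r(x-Y_j)-H_\delta(x-\bar X_j)|\leq\frac{Cr}{\max(|x-\bar X_j|,r)^2}+\frac{\mathbf 1_{|x-\bar X_j|\leq r}}{\max(|x-\bar X_j|,\delta)} .
\]
Summing over dyadic annuli with Lemma \ref{Sample}(i), we find that the averages over $j$ of the two terms are at most $Cr\ln N$ and $Cr$. With Lemma \ref{Sample}(ii) this yields
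\begin{equation}
\label{far}
\Big\|\frac1N\sum_jH_r(\cdot-Y_j)-K[\rho]\Big\|_{L^\infty}\leq C\Lambda^2r .
\end{equation}

\medskip\noindent
\emph{Step 2: the fluid.} The conjugate exponent of $p$ satisfies $2<p'\leq2+2/\ln N$, so $|y|^{-p'}\leq e^2|y|^{-2}$ for $|y|\geq1/N$. The function $w$ is bounded and supported in $B$. Splitting the Biot-Savart integral at distance $1/N$ and using H\"older's inequality, we get
\begin{equation}
\label{Kw}
\|K[w]\|_{L^\infty}\leq C/N+C\Lambda\|w\|_{L^p}\leq C\Lambda^2r .
\end{equation}
Next $|H-H_r|(x)\leq|x|^{-1}\mathbf 1_{|x|\leq r}$. By \eqref{count} and H\"older's inequality for sums,
\[
\Big\|\sum_{j\text{ single}}(H-H_r)(\cdot-X_j)\Big\|_{L^p}^p\leq(CNr^2)^{p-1}N\,\frac{2\pi r^{2-p}}{2-p}\leq C(Nr)^p\ln N .
\]
For $j$ paired, $H(\cdot-X_j)-H_r(\cdot-Y_j)$ has norm at most $C\Lambda^2$ in $L^p(B)$, and there are at most $2L^8\ln N\leq Nr$ such indices. Together with \eqref{far} and \eqref{Kw}, these bounds give $\|u^N-u\|_{L^p(B)}\leq C\Lambda^2r$. Hence \eqref{Lp} yields
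\begin{equation}
\label{close1}
\|w\|_{L^p}\leq\Big(\frac12+\frac CM\Big)\Lambda r\quad\text{on }I .
\end{equation}

\medskip\noindent
\emph{Step 3: the encounters.} Let $j\notin\{i,i^*\}$. If $i$ and $j$ are both single then $d_{ij}>\ell$, and otherwise $d_{ij}>\ell_*$. So, on $I$,
\begin{equation}
\label{theta}
|Z_i-\bar Z_i|+|Z_j-\bar Z_j|\leq\theta d_{ij},\qquad\theta:=4\Lambda r/\ell=N^{o(1)}L^{-2}.
\end{equation}
In particular Lemma \ref{Enc} applies to $X_i-X_j$ and to $X_i-\bar X_j$, with $d=d_{ij}$. Note that $\eta\leq r\leq\theta d_{ij}$ and that $\theta\ln(1/\eta)\leq\theta L\leq1$.

We split $R_i=R_i^0+R_i^1+R_i^2$, with
\begin{align*}
R_i^0&:=K[w](X_i)+\frac1N\sum_{j\notin\{i,i^*\}}H_r(X_i-Y_j)-K[\rho](X_i),\\
R_i^1&:=\frac1N\sum_{j\text{ single},\ j\neq i}(H_\eta-H_r)(X_{ij}),\\
R_i^2&:=\frac1N\sum_{j\text{ paired},\ j\notin\{i,i^*\}}\big(H_\eta(X_{ij})-H_r(X_i-\bar X_j)\big).
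\end{align*}
We estimate $R_i^0$ by \eqref{far}, \eqref{Kw} and the inequality $1/(Nr)\leq r$. We estimate $R_i^2$ by Lemma \ref{Enc}(a) and Lemma \ref{Sample}(iv). This gives
\begin{equation}
\label{R02}
|R_i^0|\leq C\Lambda^2r,\qquad\int_I|R_i^2|\leq\frac{CL^8\ln N}N\,\frac L{\ell_*}=\frac{C\delta}L .
\end{equation}

Let $J\subset I$ be a compact interval. Only the single $j\neq i$ such that $|X_{ij}|\leq r$ somewhere in $J$ contribute to $R_i^1$ on $J$. Let $\mathcal J_0$ be the set of those for which $|X_{ij}|\leq2r$ at one of the ends of $J$, and $\mathcal J_1$ the set of the others. By \eqref{count}, $\#\mathcal J_0\leq CNr^2$. Since $|V_i-V_j|\leq Cd_{ij}$, each $j\in\mathcal J_1$ spends a time at least $cr/d_{ij}$ within distance $2r$ of $X_i$ during $J$. Integrating \eqref{count} at $x=X_i(t)$ over $J$, we obtain
\[
\frac1N\sum_{j\in\mathcal J_1}\frac1{d_{ij}}\leq Cr|J|,\qquad\text{while}\qquad\frac1N\sum_{j\in\mathcal J_0}\frac1{d_{ij}}\leq\frac{Cr^2}\ell .
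\]
We apply Lemma \ref{Enc}(a) on $\mathcal J_0$, and either part of Lemma \ref{Enc} on $\mathcal J_1$:
\begin{equation}
\label{R1}
\Big|\int_JR_i^1\Big|\leq Cr|J|+\frac{CLr^2}\ell,\qquad\int_J|R_i^1|\leq CLr|J|+\frac{CLr^2}\ell .
\end{equation}
Here $Lr/\ell=N^{o(1)}/L$ tends to $0$. The bounds \eqref{R02} and \eqref{R1} also hold on the preceding time steps. Adding them, we get for every $i$ and every interval $J\subset[0,t_*]$,
\begin{equation}
\label{abs}
\int_J|R_i|\leq N^{-1/2+o(1)}\big(L|J|+L^{-1}\big).
\end{equation}

\medskip\noindent
\emph{Step 4: the single particles.} For $i$ single we have $F_i=R_i$. We integrate \eqref{Fi} from $t_n$, using \eqref{Hyp}, \eqref{R02} and the first bound in \eqref{R1}. On $I$ this gives
\[
|X_i-\bar X_i|\leq\Big(\frac12+\frac1M\Big)r,\qquad|V_i-\bar V_i|\leq\frac{\Lambda r}2+C\tau\Lambda^2r+r=\Big(\frac12+\frac CM+\frac1\Lambda\Big)\Lambda r .
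\]
We now fix $M$ so large that these bounds and \eqref{close1} make \eqref{B1} strict for large $N$.

\medskip\noindent
\emph{Step 5: the paired particles.} Let $i$ be paired, and set $x:=X_i-X_{i^*}$ and $v:=x'$. Define
\[
P(x):=\int_{|x|}^1\frac{s\,ds}{2\pi\max(s,\eta)^2},\qquad\text{so that}\quad\nabla P=H_\eta^\perp .
\]
On $[0,t_*]$ we have $|x|\leq1$, hence $0\leq P(x)\leq CL$, and
\begin{equation}
\label{rel}
v'=-\frac2N\nabla P(x)+\sigma,\qquad|\sigma|\leq C(|x|+|v|)+|R_i|+|R_{i^*}| .
\end{equation}
The energy $\mathcal E:=\ell^2+|x|^2+|v|^2+4P(x)/N$ satisfies $\mathcal E(0)\leq C\ell^2$ and
\[
\mathcal E'=2x\cdot v+2v\cdot\sigma\leq C\mathcal E+2\sqrt{\mathcal E}\,\big(|R_i|+|R_{i^*}|\big).
\]
By \eqref{abs}, $\int_0^{t_*}(|R_i|+|R_{i^*}|)\leq N^{-1/2+o(1)}L\leq\ell$. Gronwall's lemma for $\sqrt{\mathcal E}$ gives $|x|+|v|\leq C\ell$. So the two errors $Z_i-\bar Z_i$ and $Z_{i^*}-\bar Z_{i^*}$ differ by at most $C\ell$. In the equation for their sum $D$ the mutual force cancels, and
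\[
|D'|\leq C|D|+C\ell+|R_i|+|R_{i^*}|,\qquad D(0)=0 .
\]
Hence $|Z_i-\bar Z_i|\leq C\ell$ on $[0,t_*]$, and \eqref{B2} is strict.

\medskip
This completes the induction and proves \eqref{sup}. Estimate \eqref{mean} follows from \eqref{B1} and \eqref{Kw}, because $r_n\leq N^{-1/2}e^{C\Lambda}$ and the paired particles contribute at most $C\ell L^8(\ln N)/N\leq N^{-1/2}$ to the average.
\end{proof}

\begin{Remark}
The estimates \eqref{theta} and \eqref{abs} hold on the whole of $[0,T']$, and we will use them again. We also have
\begin{equation}
\label{virial}
\frac1N\int_0^{T'}|H_\eta(X_i-X_{i^*})|+\int_0^{T'}|F_i|\leq C\ell\qquad\text{for $i$ paired}.
\end{equation}
This is the classical virial argument. The function $x\cdot v/(|x|^2+\eps^2)^{1/2}$ is bounded by $C\ell$, and its derivative is at least $x\cdot v'/(|x|^2+\eps^2)^{1/2}$. One inserts \eqref{rel}, where $-x\cdot\nabla P(x)=|x||H_\eta(x)|$ and $\int|\sigma|\leq C\ell$, and lets $\eps\to0$.
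\end{Remark}

\subsection{Mean-field limit}

Let $f^N(t):=\frac1N\sum_i\delta_{Z_i(t)}$. For two signed measures with the same total mass, $W_1(\nu_1,\nu_2)$ is the supremum of $\int\phi\,d(\nu_1-\nu_2)$ over the $1$-Lipschitz functions $\phi$. For typical data we recover the stability estimate of \cite[Theorem 1]{MS}, with a constant in which the Lipschitz norm of the kernel no longer appears.

\begin{Corollary}
\label{Dob}
In both cases of Theorem \ref{Main}, for all $t\leq T'$,
\[
W_1(\omega^N(t),\omega(t))+W_1(f^N(t),f(t))\leq C\,W_1(f^N(0),f_0),
\]
with $C$ independent of $N$ and $\eta$. The right-hand side tends to $0$ in probability.
\end{Corollary}

\begin{proof}
The function $\omega^N-\omega$ has zero integral and is supported in $B$, so the first term is at most $C\|\omega^N-\omega\|_{L^1}$. By \eqref{bilip}, the second is at most $\frac1N\sum_i|Z_i-\bar Z_i|+C_0W_1(f^N(0),f_0)$. For small $c$, the balls of radius $cN^{-1/4}$ centred at the $z_i$ carry at most half of the mass of $f_0$. Thus $W_1(f^N(0),f_0)\geq cN^{-1/4}/2$, which absorbs the right-hand side of \eqref{mean}. The last assertion is the law of large numbers.
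\end{proof}

\section{The exact kernel in an irrotational fluid}
\label{Exact}

\subsection{Removal of the core}

In this section $\omega_0=0$. Then $\omega^N=\omega=0$, and \eqref{N2} is an ordinary differential equation. We also assume that $f_0$ is $C^2$ and that
\begin{equation}
\label{flat}
|\nabla f_0|+|\nabla^2f_0|\leq C_\eps f_0^{1-\eps}\qquad\text{for every }\eps\in(0,1).
\end{equation}
A condition of the same kind is used in \cite{NN}. It is satisfied by finite positive combinations of translates and dilates of the bump function $\exp(-1/(1-|z|^2))\mathbf 1_{|z|<1}$, hence by an $L^1$-dense set of probability densities.

\begin{Theorem}
\label{NoCut}
Assume $\omega_0=0$ and \eqref{flat}, and let $T>0$ and $0<a<1/48$. With probability at least $1-CN^{-1+48a}$, the solution of \eqref{N2} with $\eta=0$ satisfies
\[
\min_{i\neq j}|X_i(t)-X_j(t)|>\exp(-N^a)\qquad\text{for all }t\in[0,T],
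\]
and the estimates \eqref{sup}, \eqref{mean} and that of Corollary \ref{Dob} hold on $[0,T]$.
\end{Theorem}

Until the end of the proof, $\bZ$ denotes the solution with $\eta=e^{-L}$. It is the flow of a Lipschitz divergence-free field on $\R^{4N}$, so the map $\bz\mapsto\bZ(t)$ preserves the Lebesgue measure. We are going to show that, outside a small event, the law of $\bZ(t)$ is at most $\exp(C\sqrt L)$ times a product measure. This is enough to exclude encounters at distance $e^{-L}$.

The solution $f$ is Lipschitz. By Schauder estimates $u$ is bounded in $C^{1,1/2}$, hence so is $\rho$, hence $u$ is bounded in $C^{2,1/2}$. So $\Sigma_t^{-1}$ has bounded first and second derivatives, and $f(t)$ satisfies \eqref{flat} uniformly on $[0,T]$. Define
\[
g_t:=\frac{f(t)+N^{-1}\mathbf 1_{\Sigma_t(\mathcal B)}}{1+|\mathcal B|/N},\quad\hat\rho:=\int g_t\,d\xi,\quad h:=\ln(f+N^{-1}),\quad q:=-(\nabla_\xi h)^\perp .
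\]
The probability density $g_t$ is bounded and is transported by $\Sigma_t$, and $\|\hat\rho-\rho\|_{L^1\cap L^\infty}\leq C/N$ at each time. The product $qg_t$ is a constant multiple of $(\nabla_\xi f)^\perp$. With \eqref{flat} we obtain, for some $A=N^{o(1)}$ with $A\geq1$,
\begin{equation}
\label{q}
|q|+|\nabla_zq|\leq A,\qquad\int q\,g_t\,d\xi=0,\qquad\int|q|^2g_t\,d\xi\leq C .
\end{equation}
The function $h$ is constant along the limit flow. So, by \eqref{Fi},
\begin{equation}
\label{S}
S(t):=\sum_i\big(h(0,z_i)-h(t,Z_i(t))\big)\qquad\text{satisfies}\qquad S'=\sum_iq(t,Z_i)\cdot F_i .
\end{equation}
For $\bz\in\mathcal G_N$, \eqref{sup} shows that $Z_i(t)\in\Sigma_t(\mathcal B)$ for all $i$. Therefore
\[
f_0^{\otimes N}(\bz)\leq e^{|\mathcal B|}g_0^{\otimes N}(\bz)=e^{|\mathcal B|+S(t)}g_t^{\otimes N}(\bZ(t)).
\]
Changing variables, we get for every Borel set $\mathcal A$, every $\lambda$ and every $t\leq T$,
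\begin{equation}
\label{transfer}
\PP\big(\bz\in\mathcal G_N,\ S(t)\leq\lambda,\ \bZ(t)\in\mathcal A\big)\leq Ce^\lambda g_t^{\otimes N}(\mathcal A).
\end{equation}

To bound $S$, we cut $[0,T]$ into intervals $J_k=[s_k,s_{k+1}]$ of equal length $\Delta\in[\frac12N^{-3/4},N^{-3/4}]$, and we set $b:=\Lambda\ell\Delta$. Note that $\eta\leq b\leq1/N$. When $k$ is fixed we write $z^s=(x^s,\xi^s):=\Sigma_s\Sigma_{s_k}^{-1}z$. For $t\in J_k$ we introduce the kernels
\begin{align*}
\varphi_t(z,z')&:=q(t,z)\cdot\big(H_b(x-x')-(H_b\star\hat\rho)(t,x)\big),\\
\psi_{k,t}(z,z')&:=\frac12\int_{s_k}^t\big(\varphi_s(z^s,z'^s)+\varphi_s(z'^s,z^s)\big)\,ds,\\
\kappa_k(z,z')&:=|z-z'|\int_{J_k}\frac{b\,ds}{\max(|x^s-x'^s|,b)^2}.
\end{align*}
The kernel $\kappa_k$ counts the encounters at distance $b$. The first of the next two lemmas bounds the increment of $S$ on $J_k$ in terms of the configuration at time $s_k$. The second estimates this bound under the product measure.

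\begin{Lemma}
\label{Incr}
For $\bz\in\mathcal G_N$ there are numbers $e_k\geq0$, with $\sum_ke_k\leq N^{o(1)}$, such that for all $t\in J_k$,
\[
S(t)-S(s_k)\leq\frac1NU[\psi_{k,t}](\bZ(s_k))+\frac{CA\Lambda L}NU[\kappa_k](\bZ(s_k))+e_k .
\]
\end{Lemma}

\begin{proof}
On $J_k$ let $\tilde Z_i(t):=Z_i(s_k)^t$ and $\tilde q_i:=q(t,\tilde Z_i)$. Gronwall's lemma gives $|Z_i-\tilde Z_i|\leq C\int_{J_k}|F_i|$. By \eqref{abs} and \eqref{virial}, this is at most $N^{-1/2+o(1)}/L$ for $i$ single and at most $C\ell$ for $i$ paired. Integrating once more, we get $|X_i-\tilde X_i|\leq C\ell\Delta\leq b/2$ for all $i$.

We first replace $q(t,Z_i)$ by $\tilde q_i$ in \eqref{S}. By \eqref{abs} and \eqref{virial} again, the absolute error, integrated over $[0,T]$, is at most
\[
AN\cdot\frac{N^{-1/2+o(1)}}L\cdot N^{-1/2+o(1)}L+CA\ell^2L^8\ln N\leq N^{o(1)}.
\]
Next, in $F_i=\frac1N\sum_{j\neq i}H_\eta(X_{ij})-K[\rho](X_i)$, we replace $K[\rho](X_i)$ by $\frac{N-1}N(H_b\star\hat\rho)(\tilde X_i)$. The two differ by at most $C(b+1/N)\leq C/N$, so the total error is at most $CA$. We put both errors in the $e_k$.

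Since $H_\eta$ and $H_b$ are odd, what is left of $S'$ equals
\[
\frac1N\sum_{i\neq j}\varphi_t(\tilde Z_i,\tilde Z_j)+\frac1{2N}\sum_{i\neq j}(\tilde q_i-\tilde q_j)\cdot\big(H_\eta(X_{ij})-H_b(\tilde X_{ij})\big).
\]
The first sum integrates to $\frac1NU[\psi_{k,t}](\bZ(s_k))$. For the second, set $D_{ij}:=|Z_i(s_k)-Z_j(s_k)|$ and $\kappa_{ij}:=\kappa_k(Z_i(s_k),Z_j(s_k))$. We have $|\tilde q_i-\tilde q_j|\leq CAD_{ij}$, and \eqref{LipH} gives
\[
D_{ij}\int_{J_k}|H_b(X_{ij})-H_b(\tilde X_{ij})|\leq C\kappa_{ij}.
\]
It remains to estimate $E_{ij}:=D_{ij}\int_{J_k}|H_\eta-H_b|(X_{ij})$. Note that $|H_\eta-H_b|\leq|H_\eta|$.

If $j=i^*$, then $D_{ij}\leq C\ell$. By \eqref{virial}, the sum of $AE_{ii^*}/N$ over the paired $i$ and over $k$ is at most $CA\ell^2L^8\ln N\leq1$. We put this in the $e_k$ as well.

If $j\neq i^*$, then $cd_{ij}\leq D_{ij}\leq Cd_{ij}$ by \eqref{theta}, and $E_{ij}\leq CL$ by Lemma \ref{Enc}(a). Moreover $E_{ij}=0$ unless $|X_{ij}|\leq b$ at some time of $J_k$. At such a time $|\tilde X_{ij}|\leq2b$, so that $|\tilde X_{ij}|\leq3b$ on a subinterval of length at least $c\min(b/D_{ij},\Delta)$. Since $D_{ij}\geq c\ell$, it follows that
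\[
\kappa_{ij}\geq c\min(1,D_{ij}\Delta/b)\geq c/\Lambda .
\]
In both cases $E_{ij}\leq C\Lambda L\kappa_{ij}$, which proves the lemma.
\end{proof}

\begin{Lemma}
\label{Dev}
There is a constant $C_1$ such that, for every $k$ and $\ln N\leq\lambda\leq L$, the symmetric set
\[
\mathcal A_k(\lambda):=\Big\{\sup_{t\in J_k}\frac1N|U[\psi_{k,t}]|+\frac{CA\Lambda L}NU[\kappa_k]>C_1\Delta\lambda\Big\},
\]
where $C$ is the constant of Lemma \ref{Incr}, has $g_{s_k}^{\otimes N}$-measure at most $C_1N^4e^{-\lambda}$.
\end{Lemma}

\begin{proof}
The integral of $\varphi_s$ against $g_s$ vanishes in the variable $z'$ by the definition of $\hat\rho$, and in the variable $z$ by \eqref{q}. Since $\int|H_b(x-x')|^2\hat\rho(s,x')\,dx'\leq C\Lambda^2$, \eqref{q} also shows that $\|\varphi_s\|_2\leq C\Lambda$, and that the $L^2(g_s)$ norm of $\varphi_s$ in either variable is at most $CA\Lambda$.

Let $\alpha,\beta$ be in the unit ball of $L^2(g_s)$. By \eqref{q} and the Cauchy-Schwarz inequality, the functions $\int\alpha qg_s\,d\xi$ and $\int\beta g_s\,d\xi$ are bounded in $L^2(dx)$. They are supported in a fixed disc. As $|H_b|\leq|H|\in L^1_{\rm loc}$ and $H_b\star\hat\rho$ is bounded, Young's inequality gives $\|\varphi_s\|_{\rm op}\leq C$.

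The map $z\mapsto z^s$ carries $g_{s_k}$ to $g_s$. So $\psi:=\psi_{k,t}$ satisfies the hypothesis of Proposition \ref{Ustat} for $g=g_{s_k}$, and
\[
\|\psi\|_2\leq C\Delta\Lambda,\qquad\|\psi\|_{\rm op}\leq C\Delta,\qquad\|\psi\|_{\infty,2}\leq C\Delta A\Lambda .
\]
Since $H_b$ is odd,
\[
|\varphi_s(z,z')+\varphi_s(z',z)|\leq\frac{A|z-z'|}{\max(|x-x'|,b)}+CA .
\]
Lemma \ref{Enc}(a) with $\theta=0$ then gives $\|\psi\|_\infty\leq CA\ln N$. By Proposition \ref{Ustat}, outside a set of measure $Ce^{-\lambda}$,
\[
\frac1N|U[\psi]|\leq C\Big(\Delta\Lambda\lambda^{1/2}+\Delta\lambda+\frac{\Delta A\Lambda\lambda^{3/2}}{N^{1/2}}+\frac{A\lambda^2\ln N}N\Big)\leq C\Delta\lambda .
\]
We impose this at the points of a grid of mesh $N^{-4}$ in $J_k$. The bound extends to all $t\in J_k$, because the time derivative of $\frac1NU[\psi_{k,t}]$ is at most $CNA/b\leq N^3$ in absolute value.

By Lemma \ref{Enc}(a) we also have $0\leq\kappa_k\leq C$ for $z,z'$ in the support of $g_{s_k}$. Since $\hat\rho$ is bounded, on this support
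\[
\kappa^1(z):=\int\kappa_k(z,z')g_{s_k}(z')\,dz'\leq\mu:=C\Delta b\ln N .
\]
Proposition \ref{Ustat} applies to $\kappa_k(z,z')-\kappa^1(z)-\kappa^1(z')+\int\kappa^1g_{s_k}$. This kernel is bounded by $C$, and its three other norms are at most $C\sqrt\mu$. As $1\leq\lambda\leq N$, we obtain, outside a set of measure $Ce^{-\lambda}$,
\[
U[\kappa_k]\leq2N^2\mu+C\big(N\sqrt\mu\,\lambda+\lambda^2\big)\leq C\big(N^2\mu+L^2\big).
\]
Consequently
\[
\frac{A\Lambda L}NU[\kappa_k]\leq\Delta N^{o(1)}L\Big(Nb+\frac{L^2}{N\Delta}\Big)\leq\Delta L^3N^{-1/4+o(1)}\leq\Delta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{NoCut}]
Set $\lambda_k:=\sqrt L\,(1+2C_1\Delta)^k$ and $\lambda_*:=e^{2C_1T}\sqrt L$, so that $\ln N\leq2\lambda_k\leq2\lambda_*\leq L$. Let $\Omega$ be the set of those $\bz\in\mathcal G_N$ for which there is no $k$ such that both $S(s_k)\leq\lambda_k$ and $\bZ(s_k)\in\mathcal A_k(2\lambda_k)$. By \eqref{transfer} and Lemma \ref{Dev},
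\[
\PP(\mathcal G_N\setminus\Omega)\leq\sum_kCN^4e^{-\lambda_k}\leq CN^5e^{-\sqrt L}.
\]
We claim that on $\Omega$ we have $S\leq\lambda_{k+1}$ on $J_k$, for every $k$. Indeed $S(0)=0\leq\lambda_0$. If $S(s_n)\leq\lambda_n$ for all $n\leq k$, then $\bZ(s_n)\notin\mathcal A_n(2\lambda_n)$ for these $n$, and Lemma \ref{Incr} gives, for $t\in J_k$,
\[
S(t)\leq\sum_{n\leq k}\big(e_n+2C_1\Delta\lambda_n\big)\leq\lambda_0+\sum_{n\leq k}(\lambda_{n+1}-\lambda_n)=\lambda_{k+1}.
\]
The claim follows by induction. So \eqref{transfer} yields, for all $t\leq T$ and all Borel sets $\mathcal A$,
\begin{equation}
\label{dom}
\PP\big(\bz\in\Omega,\ \bZ(t)\in\mathcal A\big)\leq Ce^{\lambda_*}g_t^{\otimes N}(\mathcal A).
\end{equation}

On $\Omega$ the velocities are bounded, by \eqref{sup}. Hence, if $|X_{ij}|\leq\eta$ at some time, then $|X_{ij}|\leq C\eta$ at one of the times $0,\eta,2\eta,\dots$ of $[0,T]$. The set where two positions are within $C\eta$ of each other has $g_t^{\otimes N}$-measure at most $CN^2\eta^2$. Let $\Omega'$ be the subset of $\Omega$ on which $|X_{ij}|>\eta$ on $[0,T]$ for all $i\neq j$. By \eqref{dom},
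\[
\PP(\Omega\setminus\Omega')\leq\frac C\eta\,e^{\lambda_*}N^2\eta^2=CN^2e^{\lambda_*-L}\leq e^{-L/2}.
\]
Thus $\PP(\Omega')\geq1-CN^{-1+48a}$. On $\Omega'$ the solutions with core radii $e^{-L}$ and $0$ coincide, and Theorem \ref{Main} concludes the proof.
\end{proof}

\subsection{Propagation of chaos in total variation}

\begin{Corollary}
\label{TV}
Under the assumptions of Theorem \ref{NoCut}, let $f_{N,k}(t)$ be the law of $(Z_1(t),\dots,Z_k(t))$ for the system with $\eta=0$. For every $\eps>0$ and all $1\leq k\leq N$,
\[
\sup_{t\leq T}\big\|f_{N,k}(t)-f(t)^{\otimes k}\big\|_{\rm TV}\leq C_\eps\sqrt k\,N^{-1/2+\eps}.
\]
\end{Corollary}

\begin{proof}
Take $a:=\min(\eps,1/96)$. Let $\nu$ be the law of $\bZ(t)$ conditioned on $\Omega'$, and $\nu_k$ its marginal on the first $k$ particles. The set $\Omega'$ is symmetric, hence so is $\nu$. By \eqref{dom}, the relative entropy of $\nu$ with respect to $g_t^{\otimes N}$ is at most $C\sqrt L$. Relative entropy with respect to a product measure is superadditive. Applying this to $\lfloor N/k\rfloor$ disjoint blocks of $k$ particles, and then Pinsker's inequality, we get
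\[
\|\nu_k-g_t^{\otimes k}\|_{\rm TV}\leq C\big(k\sqrt L/N\big)^{1/2}.
\]
Finally $\|g_t^{\otimes k}-f(t)^{\otimes k}\|_{\rm TV}\leq Ck/N$, and $\|f_{N,k}(t)-\nu_k\|_{\rm TV}\leq2(1-\PP(\Omega'))\leq CN^{-1/2}$.
\end{proof}

\begin{Remark}
The term $\xi^\perp$ has been used only as a linear divergence-free field. If it is deleted from \eqref{VE2}, and $V_i^\perp$ from \eqref{N2}, the proofs are unchanged. Theorem \ref{NoCut} and Corollary \ref{TV} therefore hold for repulsive Coulomb particles in the plane and the Vlasov-Poisson system, whose classical solutions are global \cite{UO}.
\end{Remark}

\begin{Remark}
The assumption $\omega_0=0$ is essential for \eqref{transfer}. When the particles exchange momentum with a fluid vorticity, the map $\bz\mapsto\bZ(t)$ has no reason to preserve volume. For $\eta=0$ and $\omega_0\neq0$, our result is therefore only the conditional statement of Theorem \ref{Main}(b).
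\end{Remark}

\begin{thebibliography}{99}

\bibitem{BDJ} D.~Bresch, M.~Duerinckx, P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{DL} R.~J.~DiPerna, P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. Invent. Math. 98, 511--547, 1989.

\bibitem{Dobrushin} R.~L.~Dobrushin. Vlasov equations. Funct. Anal. Appl. 13, 115--123, 1979.

\bibitem{DJ} M.~Duerinckx, P.-E.~Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov-Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{FP} M.~Feistl-Held, P.~Pickl. On the mean-field limit for the Vlasov-Poisson system in two dimensions. arXiv:2509.17821.

\bibitem{GLZ} E.~Gin\'e, R.~Lata\l a, J.~Zinn. Exponential and moment inequalities for $U$-statistics. In High Dimensional Probability II, Progr. Probab. 47, 13--38, Birkh\"auser, 2000.

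\bibitem{GLS} O.~Glass, C.~Lacave, F.~Sueur. On the motion of a small body immersed in a two dimensional incompressible perfect fluid. arXiv:1104.5404.

\bibitem{GS} O.~Glass, F.~Sueur. Dynamics of several rigid bodies in a two-dimensional ideal fluid and convergence to vortex systems. arXiv:1910.03158.

\bibitem{Grass} P.~Grass. Microscopic derivation of Vlasov equations with singular potentials. arXiv:2105.06509.

\bibitem{HJ} M.~Hauray, P.-E.~Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. Ann. Sci. \'Ec. Norm. Sup\'er. 48, 891--940, 2015.

\bibitem{HR} C.~Houdr\'e, P.~Reynaud-Bouret. Exponential inequalities, with constants, for $U$-statistics of order two. In Stochastic Inequalities and Applications, Progr. Probab. 56, 55--69, Birkh\"auser, 2003.

\bibitem{JW} P.-E.~Jabin, Z.~Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. J. Funct. Anal. 271, 3588--3627, 2016.

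\bibitem{LM1} C.~Lacave, E.~Miot. Uniqueness for the vortex-wave system when the vorticity is constant near the point vortex. SIAM J. Math. Anal. 41, 1138--1163, 2009.

\bibitem{LM2} C.~Lacave, E.~Miot. The vortex-wave system with gyroscopic effects. arXiv:1903.01714.

\bibitem{LP} D.~Lazarovici, P.~Pickl. A mean field limit for the Vlasov-Poisson system. Arch. Ration. Mech. Anal. 225, 1201--1231, 2017.

\bibitem{Menard} M.~M\'enard. Mean-field limit derivation of a monokinetic spray model with gyroscopic effects. arXiv:2204.02145.

\bibitem{MS} A.~Moussa, F.~Sueur. A 2d spray model with gyroscopic effects. arXiv:1112.3514, whose numbering we use. Published as: On a Vlasov-Euler system for 2D sprays with gyroscopic effects. Asymptot. Anal. 81, 2013.

\bibitem{NN} P.~T.~Nam, T.~T.~Nguyen. Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

\bibitem{Serfaty} S.~Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M.~Duerinckx and S.~Serfaty. Duke Math. J. 169, 2887--2935, 2020.

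\bibitem{UO} S.~Ukai, T.~Okabe. On classical solutions in the large in time of two-dimensional Vlasov's equation. Osaka J. Math. 15, 245--261, 1978.

\end{thebibliography}
\end{document}
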